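\documentclass{amsart}

\title{The Smith-Toda complex $V(n)$ exists for $p > 8n^3+44n^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\epsilon}
\newcommand{\sma}{\wedge}
\newcommand{\mm}{/\!\!/}
\DeclareMathOperator{\conn}{conn}
\DeclareMathOperator{\fib}{fib}

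\begin{document}

\begin{abstract}
We construct the Smith-Toda complex $V(n)$, as a homotopy commutative ring spectrum, at every prime $p>8n^3+44n^2$. An explicit range of primes was previously available for $n\leq 4$, the last case being a recent theorem of Angeltveit. For general $n$, OpenAI proved existence at some unspecified prime.
\end{abstract}

\maketitle

\section{Introduction}
OpenAI recently constructed $V(4)$ at the prime $1009$ \cite{OAI:V4} and proved that each $V(n)$ exists at some prime \cite{OAI:Vn}. The second proof takes place in an ultraproduct and gives no bound on the prime. Angeltveit \cite{An26} then showed that $v_4$ survives the Adams-Novikov spectral sequence for $V(3)$ when $p\geq 7$, and that $V(4)$ exists when $p\geq 11$. His proof lists the possible targets of a differential on $v_4$ and eliminates them one at a time.

We prove a theorem of the same shape at every height.

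\begin{thm} \label{t:main}
Let $n\geq 1$ and let $p>8n^3+44n^2$ be a prime. There is a Smith-Toda complex $V(n-1)$ in whose Adams-Novikov spectral sequence the element $v_n$, of bidegree $(0,2p^n-2)$, is a permanent cycle.

Moreover, there is a finite $p$-local spectrum $X$ with
\[
 BP_*X\cong BP_*/(p,v_1,\ldots,v_n)
\]
as graded $BP_*BP$-comodules, and $X$ has a unital multiplication which is homotopy associative and homotopy commutative.
\end{thm}

The idea of obtaining the next generator from a Tate power operation on a universal algebra of coefficients, normalizing it by a connectivity estimate and detecting it in complex cobordism, is due to \cite{OAI:Vn}. In the ultraproduct everything is rational, so a finite Koszul complex is automatically a commutative algebra. At a fixed prime this fails, and the naive estimate of the coherence needed doubles with each generator. Our main contribution is a vanishing line, Theorem \ref{t:vanishing}, which avoids this doubling. Its proof uses a stratification argument modeled on Teleman's proof of the quantization theorem \cite{Te00}.

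As usual, $V(n)$ denotes any finite $p$-local spectrum with the $BP$-homology displayed above. For $n\leq 3$ it exists when $p>2n$, by work of Adams, Smith and Toda; see \cite{To71}. In the other direction, Nave \cite{Na10} proved that $V((p+1)/2)$ does not exist for $p\geq 7$. Theorem \ref{t:main} is new for $n\geq 5$. It does not recover the sharp ranges known for $n\leq 4$, and we do not determine the least prime at which $V(n)$ exists.

\subsection{Proof strategy}
We study the universal way of killing $c$ even-dimensional classes one after another. Killing them with $E_\infty$-cells gives an $E_\infty$-ring $R$. Killing them with cofibers should give a finite module $V$ with $2^c$ cells, but each step needs a multiplication on the previous one. The cells of $R/V$ all involve Dyer-Lashof operations, so they have weight at least $p$ in one of the classes. Once $p$ exceeds roughly $c^3$, the vanishing line shows that such cells carry no obstructions, and the multiplication of $R$ lifts to $V$.

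We then apply the Tate-valued Frobenius to the universal version of $v_{j-1}$. The same vanishing line shows that, after division by the appropriate power of the Euler class $t$, the result has no pole at $t=0$. Its value at $t=0$ specializes to $v_j$.

\subsection{AI assistance}
This paper was written by an AI system. Its arguments have not been checked by a human reader.

\section{Background}
Throughout, $N=2n$ and $q=2p-2$, so our hypothesis reads $p>N^2(N+11)$. All spectra, including $\bS$ and $MU$, are $p$-local.

By an \emph{algebra} we mean an $E_\infty$-ring in spectra graded by a lattice $\Gamma$ of \emph{weights}. A map of algebras may cover a homomorphism of lattices, and base change then includes regrading. We often suppress evident base changes. Tensor products and duals of modules are taken over the base algebra.

We fix a homomorphism $d:\Gamma\to 2\bZ$. A class of weight $\lambda$ and dimension $k$ has \emph{degree} $k-d(\lambda)$. We write $\conn M_\lambda$ for the lowest degree of a non-zero homotopy class of $M$ in weight $\lambda$. We write $M\langle\lambda\rangle$ for the shift of $M$ which adds $\lambda$ to weights and leaves degrees unchanged. On graded $\bF_p$-modules, shifting weight $\lambda$ by the even number $d(\lambda)$ is a symmetric monoidal equivalence. So over $\bF_p$ we may use degree as the homological grading.

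We say that $M$ is \emph{built from} some objects if, in each weight, it is obtained from them by suspensions, extensions and colimits. Lower bounds on connectivity then pass to $M$.

Let $\bP_B(M)$ be the free $B$-algebra on a module $M$, and let $\bP(x)=\bigoplus_k\bP^k(x)$ be the free algebra on a class $x$. For a $\bP(x)$-module $M$ we write $M/x$ for the cofiber of multiplication by $x$, and $M\mm x=\bS\otimes_{\bP(x)}M$. If $B$ is an algebra, then $B\mm x$ has an increasing filtration with quotients $B\otimes\bP^k(e)$, where $e$ is the cell killing $x$. The stage $k\leq 1$ is $B/x$.

\begin{lemma} \label{l:DL}
Let $x$ have degree $\delta$, and let $(\bP(x)/x)_k$ be the cofiber of $x:\bP^{k-1}(x)\to\bP^k(x)$.
\begin{enumerate}
\item If $\delta=-2$ then $(\bP(x)/x)_k$ vanishes unless $k=pl$, and then it has connectivity at least $-3l$.
\item If $\delta=-1$ then $\bP^k(x)$ vanishes unless $k=pl+e$ with $e\in\{0,1\}$, and then it has connectivity at least $-2l-e$.
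\item If $\delta\geq 0$ then $\bP^k(x)$ has connectivity at least $k\delta$. If $\delta=0$ then $H_*(\bP(x);\bF_p)$ has a basis over $\bF_p[x]$ whose members in $\bP^k(x)$ have degree at least $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mod $p$ homology of $\bP(x)$ is the free graded commutative algebra on $x$ and certain iterated Dyer-Lashof operations on $x$ \cite[Theorem IX.2.1]{BMMS}. The generators in $\bP^p(x)$ have degree at least $p\delta+p-2$ if $\delta$ is odd, and at least $p\delta+2p-3$ if $\delta$ is even. A further operation takes a class of degree $\delta'$ to one of degree at least $p\delta'$.
\end{proof}

\begin{lemma} \label{l:filter}
Let $M$ be a $\bP(x)$-module. Suppose some homomorphism $\Gamma\to\bZ$ is positive on the weight of $x$ and bounded below on the weights of $M$. Then $M$ is built from the $\bP^k(x)\otimes M\mm x$, and $M/x$ is built from the $(\bP(x)/x)_k\otimes M\mm x$.
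\end{lemma}

\begin{proof}
Filter $\bP(x)$ and $\bP(x)/x$ by the submodules of polynomial degree at least $k$, and tensor with $M$. The resulting filtrations are finite in each weight.
\end{proof}

\subsection{Towers}
The following is a fixed-prime version of the universal coefficient algebras of \cite{OAI:Vn}. Let $\ep_0,\ep_1,\ldots$ be independent weights, with arbitrary even values $d(\ep_j)$. Put $\ep_S=\sum_{i\in S}\ep_i$ and $|\sum\lambda_i\ep_i|=\sum|\lambda_i|$.

We define recursively a $\bZ^j$-graded algebra $A_j$, an $A_j$-algebra $R_j$, and a finite $A_j$-module $V_j$ with a factorization $A_j\to V_j\to R_j$ of the unit. We start with $A_0=V_0=R_0=\bS$. A \emph{multiplication} on $V_j$ is a lift $\mu:V_j\otimes V_j\to V_j$ of the product $V_j\otimes V_j\to R_j$ such that $\mu(1,-)$ and $\mu(-,1)$ are homotopic to the identity over $R_j$. Once one has been chosen, put
\[
 A_{j+1}=\bP_{A_j}\bigl(\Sigma^{-2}V_j^\vee\langle\ep_j\rangle\bigr).
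\]
There is a universal class $f_j$ in $A_{j+1}\otimes V_j$, of weight $\ep_j$ and degree $-2$. Put $R_{j+1}=(A_{j+1}\otimes R_j)\mm f_j$, and let $V_{j+1}$ be the cofiber of $\mu(f_j,-)$ on $A_{j+1}\otimes V_j$. It maps to $(A_{j+1}\otimes R_j)/f_j$, and so to $R_{j+1}$.

We will see in Corollary \ref{c:lift} that multiplications exist for $j\leq N$. Until then, a statement about $A_c$ presupposes multiplications only for $j<c$.

A \emph{tower} of length $c$ over an algebra $B$ is a map $A_c\to B$. Its \emph{core} is $B\otimes V_c$ and its \emph{envelope} is $B\otimes R_c$. Up to homotopy, lengthening a tower by one step amounts to choosing an even-dimensional homotopy class of its core. We call this \emph{attaching} the class.

The module $V_j$ has one cell $e_S$ for each $S\subset\{0,\ldots,j-1\}$, of weight $\ep_S$ and degree $-|S|$. Call a module \emph{wild} if it is built from free modules on generators of weight $p\nu+\ep_S$ and degree at least $-2|\nu|-|S|$, where $\nu\neq 0$ has non-negative coordinates. By induction and Lemma \ref{l:DL}(2), the cofiber $R_j/V_j$ is wild.

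Put $\omega(\ep_j)=2^j$. The generators of $A_c$ have weights $\ep_j-\ep_S$, on which $\omega$ is positive. So $A_c$ and $R_c$ are bounded below and of finite type in each weight, and both are $\bS$ in weight $0$.

\begin{lemma} \label{l:torsion}
Let $\fm_j$ be the fiber of $R_j\otimes V_j\to R_j$. Then
\[
 R_{j+1}=\bP_{R_j}\bigl(\Sigma^{-2}\fm_j^\vee\langle\ep_j\rangle\bigr).
\]
If $\bar f_j$ denotes the image of $f_j$ in $A_{j+1}\otimes R_j$, then $(R_j\otimes V_{j+1})[\bar f_j^{-1}]=0$.
\end{lemma}

\begin{proof}
A class in $R_j\otimes V_j$ together with a null-homotopy of its image in $R_j$ is a class in $\fm_j$. This gives the first claim.

The cells of $\fm_j$ are the $e_S$ with $S\neq\emptyset$. By induction, the weights of $R_j$ have coordinate sum at most $0$, and those of $R_j\otimes V_j$ have coordinate sum at most $j$. Hence every map $\fm_j^{\otimes (j+1)}\otimes V_j\to R_j\otimes V_j$ of $R_j$-modules is null. After tensoring with $R_j$ we can write $f_j=\bar f_j\cdot 1+y$ with $y$ in $A_{j+1}\otimes\fm_j$. So $\mu(f_j,-)$ is the sum of the scalar $\bar f_j$ and the nilpotent map $\mu(y,-)$. It becomes an equivalence when $\bar f_j$ is inverted.
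\end{proof}

\subsection{The Tate-valued Frobenius}
Let $A$ be an algebra which is bounded below and of finite type in each weight, and put $\hat A=H\bZ_p\sma A$. The space $K(\bZ_p,2)_{h\bF_p^\times}$ has $\bZ_p$-cohomology $\bZ_p[t]$ with $t\in H^q$. Let $\hat A[[t]]$ be the algebra of $\hat A$-valued cochains on this space, formed in each weight. The Bockstein maps the classifying space of $\Pi=C_p\rtimes\bF_p^\times$ to it. We therefore get natural maps of algebras
\[
 A\longrightarrow \sB A:=A\times_{\hat A}\hat A[[t]]\longrightarrow \hat A[[t]]\longrightarrow \sT A:=\hat A^{t\Pi},
\]
where $\Pi$ acts trivially. The projection $\sB A\to A$ is a retraction. Fix a null-homotopy of $p$ in $\sT\bS$. It gives a map of algebras $\sB A\mm p\to\sT A$ and an equivalence
\begin{equation} \label{eq:tate}
 \hat A[[t]][t^{-1}]/p\simeq\sT A,\qquad \pi_*\sT A=H_*(A;\bF_p)((t)).
\end{equation}
Indeed, this is the calculation $\hat H^*(\Pi;\bZ_p)=\bF_p[t^{\pm1}]$, extended first to finite complexes and then along Postnikov towers \cite[Lemma I.2.6]{NS18}.

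The Tate diagonal is lax symmetric monoidal and $\bF_p^\times$-invariant \cite[Sections III.3 and IV.1]{NS18}. Composing it with the multiplication gives a second natural map of algebras
\[
 \varphi:A\longrightarrow \sT A,
\]
which multiplies weights by $p$ and preserves dimensions. It is the total power operation: if $g$ has dimension $2k$ and $i\geq k$, the coefficient of $t^i$ in $\varphi(g)$ is a unit multiple of $Q^ig$.

\section{Some connectivity calculations}
Fix $1\leq c\leq N$. We want to bound the connectivity of $R_c$ in very negative weights. It helps to first adjoin some derivations.

\begin{notation}
For $a\leq j$ let $L_{a,j}$ be the cotangent complex of $R_j$ over $A_j\otimes R_a$. It is an $R_j$-module with one cell of weight $\ep_i$ and degree $-1$ for each $a\leq i<j$. The universal derivation gives a map $\fm_j\to L_{a,j}$, and $L_{a,j+1}$ is obtained from $L_{a,j}$ by coning off the image of $f_j$.

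Choose integers $a_1,\ldots,a_m\in\{0,\ldots,c-1\}$, called \emph{markings}, and new weights $\eta_1,\ldots,\eta_m$ with $d(\eta_\alpha)=0$. Put
\[
 Q_j=\bF_p\otimes\bP_{R_j}\Bigl(\bigoplus_{a_\alpha\leq j}\Sigma L_{a_\alpha,j}\langle-\eta_\alpha\rangle\Bigr).
\]
There are tautological derivations $L_{a_\alpha,j}\to\Sigma^{-1}Q_j\langle\eta_\alpha\rangle$, which we use to define
\[
 G_j=\Sigma^2\fib\Bigl(Q_j\otimes_{R_j}\fm_j\longrightarrow\bigoplus_{a_\alpha\leq j}\Sigma^{-1}Q_j\langle\eta_\alpha\rangle\Bigr).
\]
By Lemma \ref{l:torsion}, passing from $Q_j$ to $Q_{j+1}$ adjoins a class $f_j$ in $\fm_j$ together with null-homotopies of its derivatives. In other words,
\begin{equation} \label{eq:Q}
 Q_{j+1}=\bP_{Q_j}\bigl(G_j^\vee\langle\ep_j\rangle\bigr).
\end{equation}
\end{notation}

\begin{prop} \label{p:marked}
For $\lambda\in\bZ^c$, the connectivity of $Q_c$ in weight $-\lambda-\sum k_\alpha\eta_\alpha$ is at least
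\[
 \frac{1}{2c}\sum_\alpha k_\alpha-\frac{|\lambda|}{2}-\max(m,1)\binom{c+1}{2}.
\]
\end{prop}

We prove this by testing at points with values in $\bF=\overline{\bF}_p$. A \emph{test point} of level $j$ will be a map of algebras $x:Q_j\to\bF$, with $\bF$ in weight $0$, together with a subset $I\subset\{0,\ldots,j-1\}$ and integers $w_i$ for the other $i<j$. It covers the regrading to $\bZ\eta\oplus\bZ^I$ which sends each $\eta_\alpha$ to $\eta$, sends $\ep_i$ to $w_i\eta$ for $i\notin I$, and keeps $\ep_i$ for $i\in I$. We write $M_x$ for base change along $x$.

Test points are defined recursively, starting from $\bF_p\to\bF$. By \eqref{eq:Q}, a test point $x$ of level $j$ is extended by choosing a class $\gamma$ of degree $0$ in $(G_j)_x$. We allow two kinds of extension:
\begin{itemize}
\item $\gamma=0$, and $j$ is added to $I$;
\item $\gamma$ is a non-zero class whose weight has the form $w\eta$, and $w_j=w$.
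\end{itemize}
Define $u(\eta)=1$ and $u(\ep_i)=i-c$ for $i\in I$. The \emph{excess} of a class of weight $\lambda$ is its degree plus $u(\lambda)/2c$.

\begin{lemma} \label{l:points}
Let $x$ be a test point of level $j<c$. Then $\pi_*(G_j)_x$ has a homogeneous basis consisting of
\begin{enumerate}
\item at most $m(j-|I|+1)$ classes of degree $0$ and weight $w\eta$ with $1\leq w\leq j+1$, which span the part of degree $0$ and weight in $\bZ\eta$;
\item $|I|$ classes of degree $1$ with $u\leq j-c-1$;
\item classes of degree $-\ell\leq 0$ with $u\leq j-c+2c\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction $1\leq w_i\leq c$. Let $C$ and $E$ be the core and envelope of the tower $A_j\to Q_j\to\bF$. Let $C^+$ and $E^+$ be their parts with weights in $\bZ\eta$, and write $H^\ell=\pi_{-\ell}$.

The classes $f_i$ with $i\in I$ are zero and the others lie in $E^+$. So $E=E^+\otimes\bigotimes_{i\in I}\bP(e_i)$. Since $c^2<p$, all coordinates of all weights of $C$ are less than $p$. Every weight of $E/C$ has a coordinate which is at least $p$. So $C$ is the part of $E$ where all coordinates are less than $p$, and
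\begin{equation} \label{eq:kunneth}
 H^*C\cong H^*C^+\otimes\Lambda(e_i:i\in I).
\end{equation}

Put $s=j-|I|$. We have $H^0C^+=\bF$, and we claim the following.
\begin{itemize}
\item The tautological derivations map $H^1C^+$ injectively to $\bF^m$.
\item The dimension of $H^2C^+$ is at most $ms$.
\item For $\ell\geq1$ the weights of $H^\ell C^+$ are $w\eta$ with $1\leq w\leq(\ell-1)s+1$.
\end{itemize}
An extension of the first kind does not change $C^+$. For one of the second kind, let $f\in H^2C^+$ be the image of $\gamma$ and let $C'$ be the new core. We have an exact sequence
\[
 H^{\ell-2}C^+\xrightarrow{\ f\ }H^\ell C^+\longrightarrow H^\ell C'^+\longrightarrow e_j\cdot H^{\ell-1}C^+\xrightarrow{\ f\ }H^{\ell+1}C^+,
\]
where $e_j$ has weight $w_j\eta$. If $f\neq0$ then $H^1$ is unchanged and $w_j\leq s+1$. If $f=0$ then $\gamma$ comes from a vector in $\bF^m$ which is not in the image of $H^1C^+$. In that case $w_j=1$, and the derivations send the one new class in $H^1$ to this vector, up to sign. This proves the first claim. It follows that $\dim H^2$ grows by at most $m$. For $\ell\geq2$ the new classes in $H^\ell$ have weight at most $(s+1)+(\ell-2)s+1\leq(\ell-1)(s+1)+1$. This proves the other two claims.

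Now use the fiber sequence defining $G_j$. The classes in (1) come from $H^2C^+$ and the cokernel of the derivations on $H^1C^+$. The classes in (2) are the $e_i$ with $i\in I$. By \eqref{eq:kunneth}, the remaining classes of degree $0$ are products of such an $e_i$ with a class in $H^1C$, so they have $u\leq j-c$. For $\ell\geq1$, the classes of degree $-\ell$ lie in $H^{\ell+2}C$ and have $u\leq(\ell+1)j+1\leq j-c+2c\ell$.
\end{proof}

Say that a $Q_j$-module has \emph{finite type} if it has a finite filtration with quotients $Q_j\otimes K\langle\lambda\rangle$, where each $K$ is a bounded below complex of finite-dimensional $\bF_p$-vector spaces.

\begin{lemma} \label{l:step}
Let $M$ be a $Q_{j+1}$-module of finite type, and let $M'$ be its part with $\ep_j$-coordinate $0$. Then $M'$ is a $Q_j$-module of finite type.

Let $x$ be a test point of level $j$. If $\pi_*M_y$ lies in excess at least $h$ for every test point $y$ extending $x$, then $\pi_*M'_x$ lies in excess at least $h-\max(m,1)(j+1)$.
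\end{lemma}

\begin{proof}
The first statement holds because extended powers of a finite module have finite type.

For the second, $K=\bF\otimes_{Q_j}M$ is a module over the free $\bF$-algebra on generators dual to the basis in Lemma \ref{l:points}, each having $\ep_j$-coordinate $1$. Let $z_1,\ldots,z_r$ be the generators of type (1). They have weights $\ep_j-b_i\eta$, and we order them so that $b_1\geq\cdots\geq b_r$. Put $b_{r+1}=j-c$. Let \emph{$i$-excess} mean excess computed with $u(\ep_j)=b_i$.

Let $\bar K$ be the base change of $K$ to the polynomial ring $\bF[z_1,\ldots,z_r]$. It is a bounded below complex with finitely generated homology groups. We first compare $K$ with $\bar K$, using $(r+1)$-excess and Lemma \ref{l:DL}.
\begin{itemize}
\item A generator of type (3) has degree $\ell\geq0$ and $u\geq-2c\ell$. The free algebra on it lies in excess at least $0$.
\item A generator of type (2) has degree $-1$ and $u\geq1$. Since $p\geq4c$, the free algebra on it lies in excess at least $-1$.
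\item The homotopy of the free algebra on the $z_i$ has a basis over $\bF[z_1,\ldots,z_r]$ in excess at least $0$, because $u(z_i)\geq-2c$.
\end{itemize}
Apply Lemma \ref{l:filter} to the first two kinds of generators, and then use the Postnikov tower of the free algebra on the $z_i$. This tower converges by connectivity. We obtain a filtration of $K$ by shifts of $\bar K$, where each shift has excess at least $-|I|$ and non-negative $\ep_j$-coordinate. Since $r+|I|\leq\max(m,1)(j+1)$, it suffices to show that the part of $\bar K$ with $\ep_j$-coordinate at most $0$ has $(r+1)$-excess at least $h-r$.

Write $\Gamma_z$ for the fiber of inverting $z$. Then $\bar K$ is built from
\[
 K_i=\Gamma_{z_1}\cdots\Gamma_{z_{i-1}}\bar K[z_i^{-1}]\quad(1\leq i\leq r),\qquad K_{r+1}=\Gamma_{z_1}\cdots\Gamma_{z_r}\bar K.
\]
Where the $\ep_j$-coordinate is at most $0$, the $(r+1)$-excess is at least the $i$-excess. So it suffices to show that $K_i$ has $i$-excess at least $h-r$.

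For any module $Y$, the module $\Gamma_zY$ is built from the $\Sigma^{-1}z^{-k}\cdot Y/z$ with $k\geq1$. For $l<i$ the class $z_l^{-1}$ has non-negative $i$-excess. So it remains to show that $\bar K/(z_1,\ldots,z_{i-1})$, with $z_i$ inverted if $i\leq r$, has $i$-excess at least $h$.

For $i=r+1$ this module is $M_y$ for the extension $y$ of the first kind. For $i\leq r$, set $z_i=1$ and $\ep_j=b_i\eta$. The remaining variables then have weights in $\bN\eta$. Filtering by powers of those of positive weight, we may set these equal to $0$ as well. In each weight we now have a bounded below complex, with finitely generated homology groups, over the polynomial ring on the variables of weight $0$. By Nakayama's lemma its lowest non-zero homology group is detected in the fiber at some closed point. These fibers are modules $M_y$ for extensions $y$ of the second kind.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:marked}]
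Let $M=Q_c\langle\lambda+\sum k_\alpha\eta_\alpha\rangle$. At a test point of level $c$ we have $|u(\ep_i)|\leq c$ for all $i$. So the fibers of $M$ have excess at least $\frac1{2c}\sum k_\alpha-\frac12|\lambda|$. Apply Lemma \ref{l:step} for $j=c-1,\ldots,0$. In weight $0$, excess is the same as degree.
\end{proof}

\begin{prop} \label{p:R}
For $\lambda\in\bZ^c$ and $\nu\in\bN^c$ we have
\[
 \conn\,(R_c)_{-\lambda-p\nu}\geq\Bigl(\frac{p}{2c}-\frac{7c}{2}+3\Bigr)|\nu|-\frac{|\lambda|}{2}-\max(|\nu|,1)\binom{c+1}{2}.
\]
\end{prop}

\begin{proof}
It is enough to treat $\bF_p\otimes R_c$, which is $Q_c$ with no markings. We trade $\nu$ for markings, one coordinate at a time.

Suppose that $Q$ is $Q_c$ with the markings introduced so far, and that we want to bound it in weight $-\lambda-p\nu-\sum k_\alpha\eta_\alpha$. Let $a$ be least with $\nu_a\neq0$. Let $Q'$ have one more marking $a$, with weight $\eta'$. To obtain $Q'$ from $Q$ we adjoin a free class $y_a$ of degree $0$ and weight $\ep_a-\eta'$. We then apply $\mm y_i$ for $a<i<c$, where $y_i$ has degree $-1$ and weight $\ep_i-\eta'$.

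Multiplication by $y_a^{p\nu_a}$ embeds $\pi_*Q$ in $\pi_*(Q\otimes\bP(y_a))$. By Lemmas \ref{l:DL}(2) and \ref{l:filter}, it is therefore enough to bound $Q'$ in the weights where $p\nu_a\ep_a$ has been replaced by
\[
 k\eta'+\sum_{i>a}(pl_i+e_i)\ep_i,\qquad k=p\nu_a-\sum_{i>a}(pl_i+e_i)\geq0.
\]
Here $l_i\geq0$ and $e_i\in\{0,1\}$, and we lose $\sum(2l_i+e_i)$ in connectivity. Absorb the $l_i$ into $\nu$ and the $e_i$ into $\lambda$. If $\sum l_i=\nu_a$ then $k$ and all the $e_i$ vanish. In that case $Q'$ agrees with $Q$ in this weight, and we drop the new marking. Otherwise we keep it, and $|\nu|$ has decreased.

Repeat until $\nu=0$. In terms of the original $\nu$, we end with $m\leq|\nu|$ markings. The sum $e$ of all the $e_i$ that occurred is at most $(c-1)|\nu|$. We have $\sum k_\alpha=p|\nu|-e$, the norm $|\lambda|$ has grown by at most $e$, and the total loss is at most $2(c-1)|\nu|+e$. The result now follows from Proposition \ref{p:marked}, because
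\[
 (c-1)\Bigl(2+1+\frac12+\frac1{2c}\Bigr)\leq\frac{7c}{2}-3.\qedhere
\]
\end{proof}

We need the vanishing line for two towers at once. Let $A'_{c'}$ be a second universal algebra, on its own weights, with $c'\geq 0$ and $c+c'\leq N$. Let $P$ be either $\bS$ or $\bP(t)[t^{-1}]$, where $t$ has dimension $-q$, degree $0$ and a weight of its own. That coordinate is ignored in $|\lambda|$, in $\omega$ and in the definition of wild modules. Put
\[
 D=A_c\otimes A'_{c'}\otimes P,\qquad U=V_c\otimes V'_{c'}\otimes P.
\]

\begin{thm} \label{t:vanishing}
Let $M$ be a $D$-module which is a retract of some $U\otimes M'$, and on whose weights $\omega$ is bounded below. Suppose $M$ is built from free modules on generators of weight $\lambda+p\nu$, with $\nu\geq0$, and degree at least $h+\frac12|\lambda|-3|\nu|$. Then
\[
 \conn M_0\geq h-\binom{N+1}{2}.
\]
If $\nu\neq0$ for every generator, then $\conn M_0>h+\frac32N$.
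\end{thm}

\begin{proof}
Put $M^j=R_j\otimes_{A_j}M$, so that $M^{j+1}=M^j\mm\bar f_j$. Since $V_c$ is a finite extension of shifts of $V_{j+1}$, Lemma \ref{l:torsion} gives $M^j[\bar f_j^{-1}]=0$. So $M^j$ is built from the $\Sigma^{-1}\bar f_j^{-k}\cdot M^j/\bar f_j$ with $k\geq1$. These are shifts by weight $-k\ep_j$ and degree $2k-1$. By Lemmas \ref{l:DL}(1) and \ref{l:filter}, $M^j/\bar f_j$ is built from shifts of $M^{j+1}$ by weight $pl\ep_j$ and degree at least $-3l$. Both kinds of shift preserve the inequality in the hypothesis, and neither decreases $\nu$.

Do this at every level of both towers. We find that $M$ is built from copies of $R_c\otimes R'_{c'}\otimes P$ on generators which satisfy the same hypothesis. Now apply Proposition \ref{p:R} to both factors. Since $P$ is connective and $\binom{c+1}2+\binom{c'+1}2\leq\binom{N+1}2$, each copy has connectivity in weight $0$ at least
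\[
 h+\Bigl(\frac{p}{2N}-\frac{7N}{2}\Bigr)|\nu|-\max(|\nu|,1)\binom{N+1}{2}.
\]
Finally, $p>N^2(N+11)$ says exactly that $\frac p{2N}-\frac{7N}2-\binom{N+1}2>\frac32N$.
\end{proof}

\begin{cor} \label{c:lift}
Let $Y\to Z$ be a map of $D$-modules with wild cofiber, and let $k\geq1$. Every map $U^{\otimes k}\to Z$ lifts to $Y$, uniquely up to homotopy over $Z$.

In particular $V_c$ has a multiplication for every $c\leq N$, and this multiplication is homotopy associative and homotopy commutative.
\end{cor}

\begin{proof}
Let $M=(U^\vee)^{\otimes k}\otimes Z/Y$. The module $U^\vee$ is a retract of $U\otimes U^\vee\otimes U^\vee$, and its cells have weight $-\ep_S$ and degree $|S|$. So Theorem \ref{t:vanishing} applies with $h=1-\frac32N$ and with all $\nu\neq0$. Hence $\pi_0M_0=\pi_1M_0=0$.

For the second statement use induction on $c$, and take $Y\to Z$ to be $V_c\to R_c$. Existence of lifts for $k=2$ gives $\mu$. Uniqueness for $k=1,2,3$ gives unitality, commutativity and associativity.
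\end{proof}

\begin{lemma} \label{l:relative}
A tower of length $1+j\leq N$ over $B$ naturally determines a \emph{relative tower} of length $j$ over $B\mm f_0$, and a map $r_j$ from its core to the core of the relative tower. The map $r_0$ is $B/f_0\to B\mm f_0$. Attaching a class $f$ to the tower attaches $r_j(f)$ to the relative tower, and $r_{j+1}$ is a map of cofibers induced by $r_j$.
\end{lemma}

\begin{proof}
We treat the universal case, proving also that the two towers have the same envelope $R_{1+j}$ and that $r_j$ lies over it. Let $Y$ be the core of the relative tower. The cofiber of $Y\to R_{1+j}$ is wild over $R_1$, and hence over $A_{1+j}$. The maps $r_j\circ\mu$ and $\mu\circ(r_j\otimes r_j)$ both lift the product $V_{1+j}\otimes V_{1+j}\to R_{1+j}$. By Corollary \ref{c:lift} they are homotopic over $R_{1+j}$. Inserting $f_{1+j}$ in the first variable and taking cofibers gives $r_{j+1}$.
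\end{proof}

\begin{remark}
The bound on $p$ is cubic because of the term $\binom{c+1}2$ in Proposition \ref{p:marked}. If it could be replaced by a linear function of $c$, the same proof would give a quadratic bound. We have not been able to do this.
\end{remark}

\section{The next generator}
From now on $A_j$ and $A'_j$ denote two copies of the universal algebra with $d(\ep_i)=2p^i$. Thus $f_i$ has the dimension of $v_i$.

We first interleave the two universal towers. For $1\leq j\leq n$ we construct a tower of length $2j-1$ over $A_j\otimes A'_{j-1}\otimes\bP(t)[t^{-1}]$, with core $U_j$, whose envelope receives an algebra map from $R_j\otimes R'_{j-1}$. Given this, Corollary \ref{c:lift} lifts the map from $V_j\otimes V'_{j-1}$ to a map
\[
 \iota_j:V_j\otimes V'_{j-1}\longrightarrow U_j.
\]
It preserves $1$, because core and envelope agree in weight $0$. For $j=1$ we attach $f_0$. To pass from $j$ to $j+1$ we attach
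\[
 \beta_j=t^{-p^{j-1}}\iota_j(1\otimes f'_{j-1})
\]
and then the image of $\iota_j(f_j\otimes1)$. Both $f'_{j-1}$ and $f_j$ vanish in the new envelope, so the algebra map extends. Note that $\beta_j$ has the dimension $2p^j-2$ of $v_j$.

Map $A_j\otimes A'_j\otimes\bP(t)[t^{-1}]$ to $\sT A_j$ by the canonical map on $A_j$, by $\varphi$ on $A'_j$, and by $t\mapsto t$. We get a tower over $\sT A_j$, whose core we call $\bar U_j$. In it, $\beta_j$ has weight $p\ep_{j-1}$ and degree $-2$.

\begin{prop} \label{p:nopole}
For $1\leq j\leq n$ there is a tower of length $2j$ over $\sB A_j$, with core $W_j$, which has the following properties.
\begin{enumerate}
\item Its first class is $p$, and the base change of its relative tower along $\sB A_j\mm p\to\sT A_j$ is the tower with core $\bar U_j$.
\item The map $\iota_j(-\otimes1):V_j\to\bar U_j$ lifts to an $A_j$-linear map $\theta_j:V_j\to W_j$ preserving $1$, and $\beta_j$ lifts to a class $b_j$ in $W_j$.
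\item The first tower attaches $p$ and $f_0$. The tower for $j+1$ is obtained from the one for $j$ by attaching $b_j$ and then the image of $\theta_j(f_j)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take (3) as the definition. By Lemma \ref{l:relative}, properties (1) and (2) for $j$ imply (1) for $j+1$. So we must deduce (2) from (1).

Put $A=A_j$ and $W_j^0=A\otimes_{\sB A}W_j$. By \eqref{eq:tate}, Lemma \ref{l:relative} and induction on the length, the map $W_j\to\bar U_j$ is the base change of $W_j$ along $\sB A\to\hat A[[t]][t^{-1}]$. The cofiber of the latter map is built from $\hat A/A$ and the $t^{-i}\hat A$ with $i\geq1$, and $\sB A$ acts on these through $A$. Now $W_j^0$ is killed by a power of $p$, and $H\bZ_{(p)}/\bS$ has connectivity $q$. It follows that the cofiber of $W_j\to\bar U_j$ is built from $\Sigma^qW_j^0$.

The cells of $W_j^0$ have weight $\ep_S+p\ep_T$ and degree at least $-|S|-|T|$. So Theorem \ref{t:vanishing} applies to $V_j^\vee\otimes W_j^0$ with $h=-\frac32n$. Our hypothesis on $p$ implies
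\begin{equation} \label{eq:room}
 q-\frac p2-\frac32n-\binom{N+1}2>0,
\end{equation}
so the lift $\theta_j$ exists. It preserves $1$, because in weight $0$ the map $\pi_0W_j\to\pi_0\bar U_j$ is the identity of $\bF_p$.

The map $\theta_j$ and the multiplication on $W_j^0$ make $W_j^0$ a retract of $V_j\otimes W_j^0$. So Theorem \ref{t:vanishing} also applies to $W_j^0\langle-p\ep_{j-1}\rangle$, with $h=-\frac32n-\frac p2$. By \eqref{eq:room}, $\beta_j$ lifts as well.
\end{proof}

Call a tower $A_j\to\bS$ \emph{standard} if $f_0\mapsto p$ and, for $0<i<j$, the $BP$-Hurewicz image of $f_i$ is a unit multiple of $v_i$. Its core is then a $V(j-1)$.

\begin{lemma} \label{l:detect}
Let $A_j\to\bS$ be standard, with core $X$, and let $\rho:\bS\otimes_{A_j}W_j^0\to X$ preserve $1$. Then the $BP$-Hurewicz image of $\rho(b_j)$ is a unit multiple of $v_j$.
\end{lemma}

\begin{proof}
Put $a=j-1$. The $MU$-homology of each $V(i)$ is a quotient of $MU_*$. So, by induction, $A_j\to\bS\to MU$ factors through the tower over $A^0=\bP(g_0)\otimes\cdots\otimes\bP(g_a)$ which attaches the scalars $g_i$. Write $g=g_a$, and let $x\in MU_*$ be its image. Then $x=p$ if $a=0$, and otherwise $x$ is a polynomial generator.

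Base change along $A_j\to A^0$ and restrict to weights in $\bN\ep_a$. Only the first and last classes of the tower contribute. The modules $W_j^0$, $W_j$ and $\bar U_j$ become
\[
 \bP(g)/(p,g),\qquad \sB\bP(g)/(p,g),\qquad \sT\bP(g)/g,
\]
and $\beta_j$ becomes $t^{-p^a}\varphi(g)$. Put $\bar H=H_*(\bP(g);\bF_p)/g$. The third module has homotopy $\bar H((t))$. A class in the second which vanishes in the first maps into $t\bar H[[t]]$. The constant term of $\beta_j$ is a unit multiple of $Q^{p^a}g$, which is non-zero in $\bar H$. So $b_j$ has non-zero image $y$ in $\bP(g)/(p,g)$, in weight $p\ep_a$ and degree $-2$.

Let $e$ be the cell killing $g$. Since $\bP(g)\mm g=\bS$ vanishes in weight $p\ep_a$, we have $\Sigma(\bP(g)/g)_p\simeq\bP^p(e)$. The two bottom homology classes of $\bP^p(e)$ are $\beta Q^{p^a}e$ and $Q^{p^a}e$. By the Hurewicz theorem, $y$ corresponds to a class in $\bP^p(e)/p$ detected by a unit multiple of $Q^{p^a}e$.

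Write $H=H\bF_p$ and $k=2p^j-2$. Suppose $Y\to H$ is a map of connective $MU$-modules and $H\sma_{MU}Y$ has no homotopy in dimensions $\geq k$. For $z\in\pi_kY$, the map to $H$ extends uniquely over the cofiber of $z$. The new cell defines a class $\sigma(z)\in\pi_{k+1}(H\sma_{MU}H)$, naturally in $Y$. Recall that $\pi_*(H\sma_{MU}H)$ is exterior on the suspensions of $p$ and of the polynomial generators of $MU_*$. The classes $\bar\tau_i\in\pi_*(H\sma H)$ map to indecomposables, as one sees by writing $H\sma_{MU}H=(H\sma H)\sma_{H\sma MU}H$.

Take $Y=MU/(p,x)$. The map $Y\to H$ factors through $(MU\mm x)/p$, and the algebra map $MU\mm x\to H$ sends $e$ to a unit multiple of $\bar\tau_a$ modulo decomposables. By the description of $y$ above, $\sigma(y)$ is a unit multiple of $Q^{p^a}\bar\tau_a$ modulo decomposables. Steinberger's formula $Q^{p^a}\bar\tau_a=\bar\tau_{a+1}$ \cite[Theorem III.2.3]{BMMS} shows that $\sigma(y)$ is indecomposable.

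The unital map $MU/(p,x)\to MU\otimes_{A_j}W_j^0\to MU\sma X$ takes $y$ to the Hurewicz image of $\rho(b_j)$. Lift this image to $z\in MU_k$. By naturality $\sigma(z)=\sigma(y)$, so $z$ is a polynomial generator. Hence it maps to a unit multiple of $v_j$ in $BP_*X$.
\end{proof}

It remains to construct $\rho$. Let $\bS[s]=\Sigma^\infty_+\bN$, with $s$ in weight $-1$. Consider a tower over $\bS[s]$ whose classes have weight $0$ or $1$, and let $F$ be its core. Setting $s=1$ gives a tower over $\bS$ with core $F_0$. We call the first tower a \emph{filtration} of the second. Let $\rho:F_0\to\bar F$ be the cofiber of $s:F_1\to F_0$.

A class $b$ in $F_0$ can always be attached in weight $0$. This replaces $\bar F$ by the cofiber of a self map sending $1$ to $\rho(b)$. If $\rho(b)=0$, we can instead lift $b$ to $F_1$ and attach it in weight $1$. This leaves $\bar F$ unchanged.

\begin{thm} \label{t:induction}
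There is a standard tower of length $n+1$.
\end{thm}

\begin{proof}
For $1\leq j\leq n$ we construct a standard tower $A_j\to\bS$, and a filtration of the tower with core $\bS\otimes W_j^0$ for which $\bar F$ is a $V(j-1)$ generated by $1$. For $j=1$, send $f_0$ to $p$. Attach $p$ in weight $0$ and $f_0$ in weight $1$, so that $\bar F=\bS/p$.

Suppose this has been done for $j$. The composite
\[
 \bS\otimes V_j\xrightarrow{\ \theta_j\ }\bS\otimes W_j^0\xrightarrow{\ \rho\ }\bar F
\]
preserves $1$. So it is an isomorphism on $BP$-homology, and hence an equivalence. Extend the tower to $A_{j+1}\to\bS$ by sending $f_j$ to the class with $\rho\theta_j(f_j)=\rho(b_j)$. By Lemma \ref{l:detect} the extended tower is standard.

If $j<n$, attach $b_j$ in weight $0$. This turns $\bar F$ into a $V(j)$ in which $\rho(b_j)$ vanishes. Hence $\rho\theta_j(f_j)$ vanishes there too, and we can attach $\theta_j(f_j)$ in weight $1$. By Proposition \ref{p:nopole}(3), this is the required filtration for $j+1$.
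\end{proof}

Theorem \ref{t:main} follows. The tower of Theorem \ref{t:induction} provides a class $f_n\in\pi_{2p^n-2}V(n-1)$ whose Hurewicz image is a unit multiple of $v_n$, so $v_n$ is a permanent cycle. Its core $X$ is finite, and the unit identifies $BP_*X$ with the quotient comodule $BP_*/(p,v_1,\ldots,v_n)$. Since $n+1\leq N$, Corollary \ref{c:lift} provides the multiplication on $X$.

\end{document}
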